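\documentclass{amsart}
\usepackage{amsmath,amssymb,enumerate}
\newcommand{\bC}{\mathbb C}
\newcommand{\bR}{\mathbb R}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bG}{\mathbb G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cF}{\mathcal F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\ext}[1]{{\textstyle\bigwedge^{#1}}}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\begin{document}
\title{Mirror symmetry without fibration}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
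Let $X$ be a torus with a linear symplectic form, which need not be rational or admit a Lagrangian fibration. We prove that the homology class of every tautologically unobstructed graded Lagrangian in $X$ is a non-empty sum of non-zero integral classes which behave numerically like special Lagrangian cycles, and whose total mass is bounded by a dimensional constant times the volume. Up to the constant, this is the homological part of the decomposition predicted by Thomas, Yau, and Joyce. As an application we find, in every even dimension greater than two, tori which carry non-zero primitive middle homology classes but contain no such Lagrangian. We also show that the cohomology jump loci of these Lagrangians are unions of translated subtori. The main new tool is a bound on the Harder--Narasimhan factors of the family Floer sheaf which is uniform over all rational approximations of the symplectic form.
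\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Statement of the main result}

Abouzaid \cite{A3} proved that a smooth Lagrangian torus fibration gives a fully faithful embedding of the Fukaya category of tautologically unobstructed graded Lagrangians into a category of coherent sheaves. A basic purpose of such an embedding is to decide which Lagrangians can exist. Even among tori, however, most symplectic forms admit no Lagrangian fibration, and the expected mirror is non-commutative. In this paper we use the family Floer functor to constrain Lagrangians in \emph{all} linear symplectic tori.

Let $V$ be a real vector space of dimension $2n$, let $\Gamma\subset V$ be a lattice, and let $\omega$ be a constant symplectic form on $X=V/\Gamma$. We identify $H_k(X;\bZ)$ with $\ext k\Gamma$ and $H^k(X;\bR)$ with $\ext kV^*$, so that the cap product is contraction. A \emph{flat structure} is a choice of linear coordinates $(p,q)\in\bR^n\times\bR^n$ in which $\omega=\sum dp_j\wedge dq_j$. It determines a Euclidean metric, hence a norm on $\ext nV$, and a holomorphic volume form $\Omega=\bigwedge_j(dp_j+i\,dq_j)$.

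By a \emph{brane} we mean a non-empty closed embedded Lagrangian $L\subset X$ which is spin, graded, and \emph{tautologically unobstructed}: there is a tame almost complex structure for which every holomorphic disc with boundary on $L$ is constant. These are the objects considered in \cite{A3}. We write
\begin{equation}
W_L=\ker\big(H^2(X;\bR)\to H^2(L;\bR)\big).
\end{equation}
This is a rational subspace which contains $\omega$.

\begin{thm}\label{thm:main}
There is a constant $C$, depending only on $n$, with the following property. For every linear symplectic torus $X$ of dimension $2n$, every flat structure, and every brane $L\subset X$, there are $k\geq1$ non-zero classes $c_1,\dots,c_k\in H_n(X;\bZ)$ with $[L]=c_1+\dots+c_k$, such that
\begin{enumerate}
\item $\eta\cap c_j=0$ for all $\eta\in W_L$, and in particular $\omega\cap c_j=0$;
\item $|c_j|\leq C\,|\Omega(c_j)|$;
\item $\sum_j|\Omega(c_j)|\leq C\vol(L)$.
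\end{enumerate}
\end{thm}

A special Lagrangian satisfies these conditions with $k=1$ and $C=1$. Joyce's version \cite{Joyce} of the Thomas--Yau conjecture \cite{TY} predicts that mean curvature flow with surgeries breaks a general brane into special Lagrangian pieces, whose classes would play the role of the $c_j$. Note that the theorem produces non-zero classes even if $L$ is null-homologous.

Let $N(X)\subset H_n(X;\bZ)$ be the lattice of \emph{primitive} classes, meaning those with $\omega\cap c=0$. It is the obvious symplectic analogue of the lattice of Hodge classes. The first consequence of the theorem is an obstruction to the existence of branes.

\begin{cor}\label{cor:empty}
If $\Omega$ vanishes on $N(X)$ for some flat structure, then $X$ contains no brane.
\end{cor}

This applies whenever $N(X)=0$. More interestingly, it shows that the analogue of the Hodge conjecture for branes is false.

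\begin{cor}\label{cor:hodge}
Let $n\geq2$ and $X=\bC^n/\bZ[i]^n$. Let $\omega$ be a non-degenerate \emph{indefinite} real $(1,1)$-form which lies in no proper rational subspace of the space of real $(1,1)$-forms. Then $N(X)$ has rank two, but $X$ contains no brane.
\end{cor}

The theorem also restricts the topology of branes, including those in the standard torus. The first bound below is attained by linear Lagrangian tori.

\begin{cor}\label{cor:betti}
For every brane $L$, the restriction map $H^2(X;\bR)\to H^2(L;\bR)$ has rank at least $\binom n2$. Moreover, $C^2\vol(L)$ is at least the length of the shortest non-zero vector of $N(X)$.
\end{cor}

Our second result concerns twisted cohomology. Consider the \emph{jump loci}
\begin{equation}
\Sigma^i_r(L)=\{\rho\in\Hom(\Gamma,\bC^*)\mid\dim H^i(L;\rho|_L)\geq r\}.
\end{equation}
These are algebraic subsets of a torus whose cocharacter lattice is $\Gamma^*\subset V^*$. They turn out to have the structure which Green and Lazarsfeld \cite{GL} discovered in K\"ahler geometry.

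\begin{thm}\label{thm:jump}
If $L$ is a brane, every irreducible component of $\Sigma^i_r(L)$ is a translate of an algebraic subtorus. If $U\subset V^*$ is the real span of the cocharacters of this subtorus, then $\{v\in V\mid\omega(v,\cdot)\in U\}$ is a rational subspace of $V$.
\end{thm}

\begin{rem}
These results fall short of the Thomas--Yau--Joyce picture in three ways. We do not represent the classes $c_j$ by Lagrangians, and we do not construct a stability condition on the Fukaya category of an irrational torus. The constant in Condition (3) is expected to be $1$, which we do not prove. Finally, as in \cite{A3}, we do not treat Lagrangians which require a bounding cochain.
\end{rem}

\subsection{Earlier work}

Abouzaid and Smith \cite{AS} used mirror symmetry to study Lagrangian surfaces in the standard four-torus, and Lagrangian tori in the standard torus of any dimension. Sheridan and Smith \cite{SS} obtained non-existence results for Lagrangian tori in certain $K3$ surfaces. Entov and Verbitsky \cite{EV} carried results on Maslov zero tori over to other symplectic forms on $T^4$ and $K3$ by deforming the form. We borrow this idea, combined with Fukaya's observation \cite{Fukaya} that one can keep the almost complex structure fixed during the deformation. Corollary \ref{cor:hodge} is modelled on Voisin's theorem \cite{Voisin} that the Weil classes on a general complex torus of Weil type are not Chern classes of coherent sheaves; her proof, which uses Hermite--Einstein metrics, is different from ours.

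On the algebraic side we rely on the stability conditions on powers of an elliptic curve constructed by Liu \cite{Liu} and studied in \cite{LMPSZ,Li}. For the conjectural picture on symplectic tori see \cite{Haiden}. The comparison of mass with dimensions of $\Ext$ groups goes back to \cite{DHKK,Ikeda}. The proof of Theorem \ref{thm:jump} plays an algebraic structure against a transcendental one, in the spirit of \cite{BW}.

\subsection{A summary of the proof}

A brane survives any small deformation of $\omega$ inside $W_L$, so we may replace $\omega$ by a nearby rational form. After rescaling, the torus is then covered by the standard torus $X_0$, whose mirror $Y$ is a power of the Tate curve. The degree $d$ of this cover tends to infinity as the approximation improves, and the problem is to obtain estimates in which $d$ cancels.

The preimage of $L$ has volume $d\vol(L)$. By full faithfulness and the area formula, the $\Ext$ groups between its mirror and a fixed generator of $D^b(Y)$ have dimension $O(d\vol(L))$. This bounds the mass of the mirror, hence the classes of its Harder--Narasimhan factors, by $O(d\vol(L))$. On the other hand, these factors are invariant under the deck group. We prove that the class of any invariant object is $d$ times an integral class \emph{on $X$}. Dividing by $d$, we obtain integral classes which are bounded independently of the approximation. Only finitely many can occur, so we can pass to the limit.

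\subsection{Outline of the paper}

Section \ref{sec:mirror} collects what we need about the mirror of the standard torus. The divisibility statement is proved in Section \ref{sec:integral}. Theorem \ref{thm:main} and its corollaries are proved in Section \ref{sec:HN}, using a support property which is verified in Appendix \ref{sec:support}. Section \ref{sec:jump} is independent of the others and contains the proof of Theorem \ref{thm:jump}.

\section{The mirror of the standard torus}\label{sec:mirror}

\subsection{Line bundles and translations}

Let $V=\bR^n\times\bR^n$ with its standard flat structure, and let $X_0=V/\bZ^{2n}$, fibred by $(p,q)\mapsto p$. Each symmetric integral matrix $S$ defines a Lagrangian section $\ell_S=\{q=Sp\}$, which we orient by projection to the base. Translates of $\ell_S$ are branes.

Let $\Lambda$ be the Novikov field over $\bC$, with variable $T$. The mirror of the fibration is $(\Lambda^*)^n/T^{\bZ^n}$. It is the analytification of $Y=E^n$, where $E=\Lambda^*/T^{\bZ}$ is the Tate curve. The gerbe of \cite{A3} is trivial, because there is a Lagrangian section and the base is parallelisable. By rigid GAGA we may therefore work in $D^b(Y)$.

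Let $A_S$ be the line bundle whose sections are the functions satisfying
\begin{equation}
f(T^mz)=T^{-m\cdot Sm/2}z^{-Sm}f(z),\qquad m\in\bZ^n.
\end{equation}
The bundle $A_I$ defines the product principal polarisation. For $w\in Y$, let $t_w$ denote translation, and set $P_w=A_I\otimes t_w^*A_I^{-1}$. This flat bundle has constant factor of automorphy $w^m$. For $(p,q)\in V$, define an autoequivalence
\begin{equation}
\Phi_{(p,q)}F=t^*_{T^p}F\otimes P_{T^q}.
\end{equation}
The factors of automorphy show that $\Phi_{(p,q)}A_S\cong A_S\otimes P_{T^{q-Sp}}$.

\subsection{The input from Floer theory}

We use the following case of \cite[Corollary 1.2]{A3}, which incorporates the results of \cite{A1,A2}.

\begin{thm}[Abouzaid]\label{thm:abouzaid}
Given a finite collection of mutually transverse branes in $X_0$, family Floer theory assigns to each of them an object $\cL_L\in D^b(Y)$, and
\begin{equation}
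HF^*(L,L')\cong\Ext^*(\cL_{L'},\cL_L).
\end{equation}
\end{thm}

Since $HF^*(L,L)=H^*(L;\Lambda)$, the object $\cL_L$ is not zero.

Recall the local form of $\cL_L$ from \cite[Sections 2.2.2, 2.4 and 2.6]{A3}. Over a small polytope in the base, it is a complex of free modules over the corresponding affinoid ring. It has one summand for each intersection point $x$ of $L$ with a chosen fibre. This summand is topologically spanned by the homotopy classes of paths in the fibre from the zero section to $x$. The differential and the gluing maps count holomorphic strips, weighted by area and by parallel transport.

\begin{lem}\label{lem:section}
For a suitable grading, the mirror of a translate of $\ell_S$ is a line bundle of the form $A_S\otimes P_w$.
\end{lem}
\begin{proof}
Each local complex has a single generator, so the mirror is a shifted line bundle. In the universal cover, a lift of the section meets a lift of a fibre exactly once. All strips contributing to a given gluing map are therefore homotopic, and this map is a non-zero constant times a monomial. A generator corresponds to a lift of the section to $V$. Following the loop $m\in\bZ^n$ in the base changes this lift by $Sm$. Hence the factor of automorphy is a constant times $z^{\mp Sm}$, with a universal sign which depends on conventions.

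Replacing $\omega$ by $-\omega$ reverses this sign and does not change the class of branes. We may thus assume from now on that the exponent is $-Sm$, and the lemma follows.
\end{proof}

Now let $\Gamma\supset\bZ^{2n}$ be a lattice in $V$, and let $\pi\colon X_0\to X=V/\Gamma$ be the covering map. The preimage $L_0$ of a brane $L\subset X$ is again a brane.

\begin{lem}\label{lem:invariant}
Fix finitely many translates of sections $\ell_S$, whose images in $X$ are transverse to $L$ and to each other. After a $C^\infty$-small Hamiltonian perturbation of $L$, we can apply Theorem \ref{thm:abouzaid} to a collection containing $L_0$ and these sections in such a way that
\begin{equation}
\Phi_\gamma\cL_{L_0}\cong\cL_{L_0}\quad\text{for all }\gamma\in\Gamma.
\end{equation}
\end{lem}
\begin{proof}
The fibration descends to $X$. We make the choices required in \cite{A3} (perturbation, covering by polytopes, almost complex structures, and paths of fibres) on $X$, for $L$ and the images of the sections. We take the polytopes sufficiently small, and lift everything to $X_0$. All the curves involved have simply connected domains, so regularity and the reverse isoperimetric inequality are inherited by the lifted data.

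Translation by $\gamma=(p,q)\in\Gamma$ preserves $L_0$ together with these data. It therefore identifies the family Floer complex with itself, up to two changes. First, it moves the base by $p$, which pulls the sheaf back by $t_{T^{\pm p}}$. Second, it replaces the zero section by the constant section at height $q$. This multiplies the gluing map from a fibre over $p'$ to a fibre over $p''$ by the weight $T^{\pm q\cdot(p''-p')}$ of the region between the two sections, and so tensors the sheaf by $P_{T^{\pm q}}$.

The two signs are universal. They agree, because translation by $(p,Sp)$ preserves $\ell_S$, whereas $\Phi_{(p,-Sp)}$ does not in general preserve its mirror. Thus $\cL_{L_0}$ is fixed by $\Phi_{\pm\gamma}$, which is the claim.
\end{proof}

\subsection{The homology class of a sheaf}\label{sec:class}

The field $\Lambda$ is algebraically closed, of characteristic zero, and has the cardinality of the continuum. Fix an abstract isomorphism $\Lambda\cong\bC$, so that $Y$ becomes a complex abelian variety. Choose an oriented basis $(\lambda,\mu)$ of $H_1(E;\bZ)$, and write the points of $Y$ as $x\lambda+y\mu$ with $x,y\in\bR^n/\bZ^n$. Then
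\begin{equation}
c_1(A_S)=\theta_S=\sum_{j,k}S_{jk}\,dx_j\wedge dy_k .
\end{equation}

The $j$-invariant of $E$ is transcendental, so $E$ has no complex multiplication. The Hodge ring of $E^n$ is then generated by the divisor classes $\theta_S$ \cite{Tate}. It follows that every Chern character is a rational linear combination of the classes $\ch(A_S)=e^{\theta_S}$.

We regard $\ch(F)$ as a polynomial in $dx$ and $dy$. Let $T_x\subset Y$ be the real torus $\{y=0\}$, and define
\begin{equation}\label{eq:phi}
\varphi(F)=\int_{T_x}\exp\Big(-\sum_jdx_j\wedge dq_j\Big)\wedge\ch(F)(dx,dp)\ \in\ \ext{*}V^*.
\end{equation}
For $F=A_S$, the integrand is the exponential of $\sum_jdx_j\wedge(S\,dp-dq)_j$. Hence $\varphi(A_S)=\pm\bigwedge_j(dq-S\,dp)_j$, which is Poincar\'e dual in $X_0$ to $\pm[\ell_S]$, with a sign depending only on $n$. By linearity, $\varphi(F)$ is always homogeneous of degree $n$, and it does not depend on the basis $(\lambda,\mu)$.

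Let $c(F)\in\ext nV$ be the Poincar\'e dual of $\varphi(F)$ in $X_0$, with the sign normalised so that $c(A_S)=[\ell_S]$. Define the \emph{central charge}
\begin{equation}
Z(F)=-\int_Ye^{-i\theta_I}\ch(F).
\end{equation}

\begin{lem}\label{lem:class}
There is a sign $\epsilon$, depending only on $n$, such that for all $F\in D^b(Y)$ and all $S$,
\begin{equation}
\omega\cap c(F)=0,\qquad\Omega(c(F))=-i^nZ(F),\qquad\chi(A_S,F)=\epsilon\;c(F)\cdot[\ell_S].
\end{equation}
\end{lem}
\begin{proof}
It suffices to consider $F=A_{S'}$. The first identity holds because $\ell_{S'}$ is Lagrangian. The second reads $\det(I+iS')=i^n\det(S'-iI)$. In the third, both sides equal $\det(S'-S)$ up to a universal sign.
\end{proof}

\section{Integrality of invariant objects}\label{sec:integral}

Let $\Gamma\supset\bZ^{2n}$ be a lattice, let $G=\Gamma/\bZ^{2n}$, and let $d=|G|$. A cycle in $X_0$ which is the preimage of a cycle in $V/\Gamma$ has class in $d\cdot\ext n\Gamma$. We now prove the mirror statement.

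\begin{prop}\label{prop:integral}
If $F\in D^b(Y)$ satisfies $\Phi_\gamma F\cong F$ for all $\gamma\in\Gamma$, then $c(F)\in d\cdot\ext n\Gamma$.
\end{prop}

Poincar\'e duality in $X_0$ is contraction with a generator of $\ext{2n}\bZ^{2n}=d\cdot\ext{2n}\Gamma$. The conclusion is therefore equivalent to $\varphi(F)\in\ext n\Gamma^*$. We first prove this for sheaves which are Gieseker stable with respect to $A_I$; these may be supported in any dimension.

\begin{lem}\label{lem:stable}
If $F$ is a Gieseker stable sheaf with $\Phi_\gamma F\cong F$ for all $\gamma\in\Gamma$, then $\varphi(F)\in\ext n\Gamma^*$.
\end{lem}
\begin{proof}
Let $A=Y\times Y$. Consider the flat family $\cF$ on $A\times Y$ whose fibre over $(u,w)$ is $t_u^*F\otimes P_w$. It is the pullback of $F$ under addition, tensored with the Poincar\'e bundle.

Choose $N$ with $N\Gamma\subset\bZ^{2n}$. The point $T^{1/N}\in E$ has order exactly $N$, so we can choose the basis in Section \ref{sec:class} so that $T^{1/N}=\mu/N$. The homomorphism
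\begin{equation}
\iota\colon V/\bZ^{2n}\to A,\qquad\iota(p,q)=(p\mu,q\mu),
\end{equation}
then sends $(p,q)\in\Gamma$ to $(T^p,T^q)$. We use it to regard $G$ as a subgroup of $A$.

Let us restrict $\cF$ along $\iota$, and to $T_x\subset Y$. The Poincar\'e bundle has first Chern class $-\sum(dx_j\wedge dy'_j+dx'_j\wedge dy_j)$, where $w=x'\lambda+y'\mu$. This restricts to $-\sum dx_j\wedge dq_j$. The pullback of $\ch(F)$ under addition restricts to $\ch(F)(dx,dp)$. Hence
\begin{equation}\label{eq:family}
\int_{T_x}(\iota\times\mathrm{id})^*\ch(\cF)=\varphi(F).
\end{equation}

The family $\cF$ defines a morphism from $A$ to the moduli space of stable sheaves. By hypothesis this morphism is $G$-invariant on closed points. As $A$ is reduced, it factors through the abelian variety $B=A/G$. The moduli space carries a universal sheaf twisted by a Brauer class (see \cite[Section 3.3]{Cal} and \cite[Sections 4.3 and 4.6]{HL}). Pulling back, we obtain a sheaf $\mathcal U$ on $B\times Y$, twisted by a class $\alpha\in\operatorname{Br}(B)$. Since stable sheaves are simple, the pullback of $\mathcal U$ to $A\times Y$ is the tensor product of $\cF$ with a twisted line bundle on $A$.

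The image of $\alpha$ in $H^3(B;\bZ)$ is torsion, and so it vanishes because $B$ is a torus. There is thus a \emph{topological} $\alpha^{-1}$-twisted line bundle on $B$. As in \cite[Section 1]{HS}, we tensor it with a finite resolution of $\mathcal U$ by twisted vector bundles. The result is a class $\kappa$ in the topological $K$-theory of $B\times Y$. The pullback of $\ch(\kappa)$ to $A\times Y$ is $e^\beta\ch(\cF)$ for some $\beta\in H^2(A;\bZ)$.

The map $\iota$ descends to a map $V/\Gamma\to B$, so we may restrict $\kappa$ to the torus $V/\Gamma\times T_x$. On a torus, the Chern character takes values in integral cohomology. Integrating over $T_x$ and using Equation \eqref{eq:family}, we find that
\begin{equation}
e^{\iota^*\beta}\wedge\varphi(F)\in H^*(V/\Gamma;\bZ)=\ext{*}\Gamma^*.
\end{equation}
Since $\varphi(F)$ is homogeneous of degree $n$, it is the component of this class in degree $n$.
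\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:integral}]
The functors $\Phi_\gamma$ are exact for the standard $t$-structure. Each cohomology sheaf of $F$ is therefore invariant, and we may assume that $F$ is a sheaf. Using the torsion, Harder--Narasimhan, and Jordan--H\"older filtrations, we decompose $F$ into Gieseker stable sheaves. These factors and their multiplicities are canonical. Since $\Phi_\gamma$ preserves Hilbert polynomials, $G$ permutes them.

Consider the orbit of a factor $F_0$ with stabiliser $\Gamma_0/\bZ^{2n}$. It contributes an integral multiple of $[\Gamma:\Gamma_0]\,\varphi(F_0)$ to $\varphi(F)$. By Lemma \ref{lem:stable} applied to $\Gamma_0$, we have $\varphi(F_0)\in\ext n\Gamma_0^*$. Finally, choosing bases in which the inclusion $\Gamma_0\subset\Gamma$ is diagonal shows that $[\Gamma:\Gamma_0]\cdot\ext n\Gamma_0^*\subset\ext n\Gamma^*$.
\end{proof}

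\section{Harder--Narasimhan factors of branes}\label{sec:HN}

\subsection{Statement of the algebraic results}

A stability condition \cite{Bridgeland} equips each non-zero object $F$ with a canonical Harder--Narasimhan filtration. Its factors $F_j$ are semistable and satisfy $Z(F_j)\neq0$. The \emph{mass} of $F$ is $m(F)=\sum|Z(F_j)|$. Mass is additive on direct sums and subadditive on exact triangles \cite[Proposition 3.3]{Ikeda}. In Appendix \ref{sec:support}, we deduce the following statement from \cite{Liu,LMPSZ}.

\begin{prop}\label{prop:stability}
There is a stability condition $\sigma$ on $D^b(Y)$ with central charge $Z$, which is fixed by all translations and by tensoring with all the bundles $P_w$. There is a constant $C_1$ such that $|c(F)|\leq C_1|Z(F)|$ for every $\sigma$-semistable object $F$.
\end{prop}

From now on, mass is measured with respect to $\sigma$. All constants $C_i$ depend only on $n$.

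\begin{lem}\label{lem:mass}
There is a constant $C_2$ such that, for all $F\in D^b(Y)$ and all $w_0,\dots,w_n\in Y$,
\begin{equation}
m(F)\leq C_2\sum_{j=0}^n\dim\Ext^*(A_{3jI}\otimes P_{w_j},F).
\end{equation}
\end{lem}
\begin{proof}
The bundle $A_{3I}$ is very ample, so $\mathcal G=\bigoplus_{j=0}^nA_{3jI}$ split-generates $D^b(Y)$ \cite[Theorem 4]{Orlov}. Hence $\mathcal G^\vee\boxtimes\mathcal G$ split-generates $D^b(Y\times Y)$ \cite[Lemma 3.4.1]{BV}. The structure sheaf of the diagonal is thus a summand of an iterated extension of finitely many, say $M$, shifts of $\mathcal G^\vee\boxtimes\mathcal G$. Applying this kernel to $F$, we see that $F$ is a summand of an iterated extension of $M$ shifts of $\mathrm{RHom}(\mathcal G,F)\otimes\mathcal G$. Therefore
\begin{equation}\label{eq:mass}
m(F)\leq M\,m(\mathcal G)\dim\Ext^*(\mathcal G,F).
\end{equation}

The function $w\mapsto\dim\Ext^*(A_{3jI}\otimes P_w,F)$ is upper semicontinuous, so it attains its minimum on a dense open set. Choose $w$ at which all $n+1$ of these functions are minimal. Now apply Equation \eqref{eq:mass} to $F\otimes P_w^{-1}$, which has the same mass as $F$.
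\end{proof}

\subsection{Rational flat structures}

Call a flat structure \emph{rational} if the coordinates take rational values on $\Gamma$.

\begin{prop}\label{prop:rational}
Theorem \ref{thm:main} holds for rational flat structures, with Condition (1) replaced by $\omega\cap c_j=0$.
\end{prop}
\begin{proof}
The statement is unchanged if we divide the coordinates by a positive integer and rescale $\omega$ accordingly. We may therefore assume that $\Gamma$ contains $\bZ^{2n}$, say with index $d$. The preimage $L_0\subset X_0$ of $L$ has volume $d\vol(L)$, and its class in $\ext nV$ is $d[L]$.

The classes $[\ell_S]$ span the space of primitive vectors in $\ext nV$. Indeed, this is an irreducible representation of the symplectic group, hence is spanned by Lagrangian planes, and the planes $\ell_S$ are Zariski dense among these. Fix a finite set $\mathcal S$ of matrices whose classes span, and which contains $3jI$ for $0\leq j\leq n$.

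The map $L_0\times\ell_S\to X_0$ given by subtraction has Jacobian at most $1$ in absolute value, and $X_0$ has unit volume. By the area formula,
\begin{equation}
\int_{X_0}\#\big(L_0\cap(\ell_S+v)\big)\,dv\leq d\vol(L)\vol(\ell_S).
\end{equation}
By Sard's theorem, we can thus choose translates $\ell'_S$ of $\ell_S$, for $S\in\mathcal S$, which satisfy the transversality hypothesis of Lemma \ref{lem:invariant} and such that
\begin{equation}\label{eq:crofton}
\#(L_0\cap\ell'_S)\leq2d\vol(L)\vol(\ell_S).
\end{equation}
The small perturbation in that lemma does not change these intersection numbers. Let $F=\cL_{L_0}$, which is non-zero and $\Gamma$-invariant.

By Theorem \ref{thm:abouzaid} and Lemma \ref{lem:section}, there are points $w_S\in Y$ with
\begin{equation}\label{eq:ext}
\Ext^*(A_S\otimes P_{w_S},F)\cong HF^*(L_0,\ell'_S).
\end{equation}
The dimension of the right hand side is bounded by Equation \eqref{eq:crofton}. Lemma \ref{lem:mass} then gives
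\begin{equation}\label{eq:bound}
m(F)\leq C_3\,d\vol(L).
\end{equation}

Next we identify $c(F)$. The gradings chosen in Lemma \ref{lem:section} orient all the sections in the same way relative to the base. Taking Euler characteristics in Equation \eqref{eq:ext} and using Lemma \ref{lem:class}, we obtain $c(F)\cdot[\ell_S]=\pm[L_0]\cdot[\ell_S]$, with a sign independent of $S\in\mathcal S$. Both $c(F)$ and $[L_0]$ are primitive, and the intersection form is non-degenerate on primitive vectors. Hence $c(F)=\pm d[L]$.

Let $F_1,\dots,F_k$ be the Harder--Narasimhan factors of $F$; we have $k\geq1$ because $F\neq0$. Each $\Phi_\gamma$ fixes both $\sigma$ and $F$, so it fixes every $F_j$ up to isomorphism. By Proposition \ref{prop:integral}, we can write $c(F_j)=\pm d\,c_j$ with $c_j\in\ext n\Gamma$, choosing the sign so that $\sum c_j=[L]$. Lemma \ref{lem:class} gives $\omega\cap c_j=0$ and $d\,|\Omega(c_j)|=|Z(F_j)|$, which is not zero. Proposition \ref{prop:stability} and Equation \eqref{eq:bound} now become
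\begin{equation}
|c_j|\leq C_1|\Omega(c_j)|,\qquad\sum_j|\Omega(c_j)|\leq C_3\vol(L).\qedhere
\end{equation}
\end{proof}

\subsection{Passing to the limit}

\begin{lem}\label{lem:deform}
Let $L$ be a brane, and let $\omega_\nu\in W_L$ be a sequence converging to $\omega$. For large $\nu$ there are diffeomorphisms $\psi_\nu$ of $X$, converging smoothly to the identity, such that $\psi_\nu(L)$ is a brane for $\omega_\nu$.
\end{lem}
\begin{proof}
Choose a linear map $\eta\mapsto a_\eta$ from $W_L$ to the space of $1$-forms on $X$, such that $\eta-da_\eta$ vanishes on $L$. The forms $\omega'_\nu=\omega_\nu-da_{\omega_\nu-\omega}$ vanish on $L$ and converge smoothly to $\omega$. Moser's argument gives $\psi_\nu\to\mathrm{id}$ with $\psi_\nu^*\omega_\nu=\omega'_\nu$.

Let $J$ be a tame almost complex structure for which $L$ bounds only constant discs. Tameness is an open condition, so $J$ tames $\omega'_\nu$ for large $\nu$. Then $(\psi_\nu)_*J$ tames $\omega_\nu$, and $\psi_\nu(L)$ bounds only constant discs for it. The spin structure is transported by $\psi_\nu$, and the Maslov class still vanishes by continuity.
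\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Since $W_L$ is rational, we can choose rational forms $\omega_\nu\in W_L$ converging to $\omega$. Avoiding finitely many proper subspaces at each step, we arrange that any $\dim W_L$ of them are linearly independent.

Approximate the symplectic basis which defines the flat structure by rational bases, and apply the symplectic Gram--Schmidt process for $\omega_\nu$. This process is continuous and uses only field operations. We obtain rational flat structures for $\omega_\nu$, whose norms $|\cdot|_\nu$ and volume forms $\Omega_\nu$ converge to the given ones.

Apply Proposition \ref{prop:rational} to the branes $\psi_\nu(L)$ of Lemma \ref{lem:deform}. Their homology class is $[L]$, and their volumes converge to $\vol(L)$. We obtain decompositions $[L]=\sum_jc_j^\nu$ into non-zero elements of the fixed lattice $\ext n\Gamma$, and $\sum_j|c_j^\nu|_\nu$ is bounded independently of $\nu$. There are only finitely many such decompositions. Passing to a subsequence, we may assume that $c^\nu_j=c_j$ does not depend on $\nu$.

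Conditions (2) and (3) hold in the limit, with $C=\max(C_1,C_3)$. Each $c_j$ is annihilated by infinitely many of the forms $\omega_\nu$. These span $W_L$, which proves Condition (1).
\end{proof}

\subsection{Proofs of the corollaries}

For Corollary \ref{cor:empty}, it suffices to note that the class $c_1$ lies in $N(X)$ and that $\Omega(c_1)\neq0$ by Condition (2).

\begin{proof}[Proof of Corollary \ref{cor:hodge}]
The real $(1,1)$-forms annihilating an integral class form a rational subspace. By the hypothesis on $\omega$, an element of $N(X)$ is therefore annihilated by every $dz_j\wedge d\bar z_k$. This says exactly that it is a sum of multivectors of types $(n,0)$ and $(0,n)$. The real multivectors of this form make up a rational plane, so $N(X)$ has rank two.

Choose complex linear coordinates in which
\begin{equation}
\omega=\tfrac i2\sum_{j\leq r}dw_j\wedge d\bar w_j-\tfrac i2\sum_{j>r}dw_j\wedge d\bar w_j ,
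\end{equation}
where $0<r<n$. The functions $w_1,\dots,w_r,\bar w_{r+1},\dots,\bar w_n$ are the complex coordinates of a flat structure. Its form $\Omega$ has type $(r,n-r)$, and hence vanishes on $N(X)$. Corollary \ref{cor:empty} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:betti}]
The volume bound is immediate from Conditions (2) and (3). By Condition (1), the codimension of $W_L$ is at least the rank of the map $\eta\mapsto\eta\cap c_1$ on $\ext2V^*$. A generic one-parameter group of diagonal matrices degenerates the line spanned by $c_1$ to that of a decomposable vector. The rank cannot increase in the limit, and for a decomposable vector it equals $\binom n2$.
\end{proof}

\section{Cohomology jump loci}\label{sec:jump}

Let $\bG=\Hom(\Gamma,\Lambda^*)$, considered as a rigid analytic torus. It carries the valuation map $\val\colon\bG\to V^*$, and we write $\bG_1=\val^{-1}(0)$ for the affinoid of unitary characters. For $\gamma\in\Gamma$, let $a_\gamma=T^{\omega(\gamma,\cdot)}\in\bG$. Fix $i$ and $r$, and write $\Sigma$ for $\Sigma^i_r(L)$. It is cut out by minors of the cellular differentials of $L$, so its $\Lambda$-points form the jump locus for $\Lambda$-valued characters.

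\begin{lem}\label{lem:extend}
There is a closed analytic subset $\cZ\subset\bG$, invariant under all the $a_\gamma$, with $\cZ\cap\bG_1=\Sigma(\Lambda)\cap\bG_1$.
\end{lem}
\begin{proof}
Equip $X\times X$ with the form $\omega\oplus-\omega$. For every $\omega$, the map $(x,y)\mapsto y-x$ is a Lagrangian torus fibration over $V/\Gamma$, whose fibre over $0$ is the diagonal $\Delta$. The flux identifies $v\in V$ with $\pm\omega(v,\cdot)\in H^1(\Delta;\bR)$, so the mirror is $\bG/\{a_\gamma\}$.

The product $L\times L$ is a brane, for the almost complex structure $J\oplus-J$. By \cite{A1,A3}, it defines a twisted perfect complex on the mirror, whose fibre at $\rho\in\bG_1$ computes $HF^*(L\times L,(\Delta,\rho))$. The twisting does not affect the dimensions of the cohomology groups of the fibres. The loci where these dimensions are at least $r$ are closed analytic subsets, and they lift to subsets of $\bG$ invariant under the $a_\gamma$.

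A strip in $X\times X$ with boundary on $L\times L$ and $\Delta$ unfolds to a strip in $X$ with both boundaries on $L$. This gives the standard isomorphism of the above group with $HF^*(L,(L,\rho))$, up to a shift and a sign character of $\Gamma$ \cite{WW}. Since $L$ bounds no non-constant disc and $\rho$ is unitary, the latter group is $H^*(L;\rho|_L)$. We take $\cZ$ to be the jump locus in the appropriate degree, translated by the sign character.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:jump}]
Let $\Sigma_0$ be an irreducible component of $\Sigma$. We use the same name for its analytification over $\Lambda$, which is irreducible \cite{Conrad}. Its $\bC$-points lie in $\bG_1$, so $\cZ$ contains a non-empty admissible open subset of $\Sigma_0$, hence all of $\Sigma_0$. Near a general $\bC$-point of $\Sigma_0$, the sets $\cZ$ and $\Sigma_0$ coincide. Thus $\Sigma_0$ is an irreducible component of $\cZ$, and so is every translate $a_\gamma\Sigma_0$.

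Let $\Gamma_0=\{\gamma\mid a_\gamma\Sigma_0=\Sigma_0\}$, and let $U'\subset V^*$ be the image of $\Gamma_0\otimes\bR$ under $\omega$. Choose a bounded integral affine polytope $K\subset V^*$ whose translates by the lattice $\omega(\Gamma,\cdot)$ cover $V^*$. Only finitely many irreducible components of $\cZ$ meet the affinoid $\val^{-1}(K)$. Hence the elements $\gamma$ for which $\val(a_\gamma\Sigma_0)$ meets $K$ lie in finitely many cosets of $\Gamma_0$. It follows that $\val(\Sigma_0)$ stays within bounded distance of $U'$.

Since $\Sigma_0$ is defined over the trivially valued field $\bC$, the set $\val(\Sigma_0)$ is a polyhedral cone of dimension $\dim\Sigma_0$ \cite{BG}. It is therefore contained in $U'$.

Let $H$ be the identity component of the stabiliser of $\Sigma_0$ in the algebraic torus, and let $U$ be the real span of its cocharacters. For $\gamma\in\Gamma_0$, some power of $a_\gamma$ lies in $H(\Lambda)$. Hence $U'\subset U$, and
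\begin{equation}
\dim\Sigma_0\leq\dim U'\leq\dim U=\dim H\leq\dim\Sigma_0 .
\end{equation}
We conclude that $\Sigma_0$ is a coset of $H$ and that $U=U'$. The preimage of $U$ under $\omega$ is thus the rational subspace $\Gamma_0\otimes\bR$.
\end{proof}

\appendix
\section{The support property}\label{sec:support}

The purpose of this appendix is to prove Proposition \ref{prop:stability}. Stability conditions with the full numerical support property have recently been obtained in much greater generality \cite{Cheng,GRRZ}. We include a short argument because we need a specific central charge. It adapts the use of isogenies in \cite{Li}.

For $u\in\bR^n$, write $\theta_u=(u\cdot dx)\wedge(u\cdot dy)$, and let $e_1,\dots,e_n$ be the standard basis. We use three results.
\begin{enumerate}[(a)]
\item For each rational $a>0$, there is a stability condition $\sigma^a$ on $Y$ with central charge $Z^a(F)=-\int e^{-ia\theta_I}\ch(F)$, for which skyscraper sheaves have phase $1$. There is a constant $K_a$ such that every $\sigma^a$-semistable object $F$ satisfies
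\[
\Big|\int_Y\theta_{e_{j_1}}\cdots\theta_{e_{j_s}}\ch(F)\Big|\leq K_a|Z^a(F)|
\]
for all $j_1<\dots<j_s$ with $0\leq s\leq n$. See \cite[Theorem 5.9]{Liu} and \cite[Theorem 4.5]{LMPSZ}.
\item A stability condition on $Y$, with respect to a given numerical lattice, is determined by its central charge and by the phase of skyscraper sheaves \cite[Theorem 1.1]{LMPSZ}. The image of $Z^a$ is discrete, so it can be used as this lattice for any slicing with central charge $Z^a$.
\item Let $f\colon Y\to Y$ be a finite morphism such that tensoring with $f_*\cO_Y$ preserves the semistable objects of each phase for a stability condition $\tau$. Then there is an induced stability condition in which $F$ is semistable of a given phase if and only if $f_*F$ is. Its central charge is $Z_\tau\circ f_*$ \cite[Corollary 2.2.2]{Polishchuk}.
\end{enumerate}

\begin{proof}[Proof of Proposition \ref{prop:stability}]
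Translations and tensoring with $P_w$ preserve Chern characters and permute the skyscraper sheaves. By (b), they fix every $\sigma^a$. We set $\sigma=\sigma^1$.

Let $O$ be a rational orthogonal matrix with rows $u_1,\dots,u_n$, and let $k$ be a positive integer such that $kO$ is integral. The isogeny $f$ defined by $kO$ satisfies $f^*\theta_{e_j}=k^2\theta_{u_j}$ and $f^*\theta_I=k^2\theta_I$. The sheaf $f_*\cO_Y$ is a direct sum of flat line bundles, so (c) applies to $\sigma^{1/k^2}$. By Riemann--Roch, the induced stability condition has central charge $Z$, and it gives phase $1$ to skyscraper sheaves. By (b), it is equal to $\sigma$.

Consequently, if $F$ is $\sigma$-semistable, then $f_*F$ is $\sigma^{1/k^2}$-semistable. Applying (a) to $f_*F$, we find a constant $K_O$, independent of $F$, with
\begin{equation}\label{eq:support}
\Big|\int_Y\theta_{u_1}\cdots\theta_{u_s}\ch(F)\Big|\leq K_O|Z(F)|,\qquad0\leq s\leq n.
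\end{equation}

It remains to see that these products, as $O$ varies, span the real Hodge ring. Symmetric matrices are spanned by those of rank one, so this ring is spanned by the products $\theta_{u_1}\cdots\theta_{u_s}$ with arbitrary $u_j\in\bR^n$. Such a product depends only on $u_1\wedge\dots\wedge u_s$, and is quadratic in it. We may therefore take the $u_j$ to be orthonormal. Since $O(n,\bQ)$ is dense in $O(n,\bR)$, finitely many rational orthogonal matrices suffice to span.

The intersection pairing is non-degenerate on the Hodge ring. Equation \eqref{eq:support} for these finitely many matrices thus bounds the norm of $\ch(F)$ by a fixed multiple of $|Z(F)|$. The same then holds for $c(F)$, which depends linearly on $\ch(F)$.
\end{proof}

\end{document}
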